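\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\eproof}{\mbox{\ }\hfill $\Box$ \par \vskip 10pt}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\av}{\operatorname{av}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Resolvent bounds for singular potentials]{The sharp exponent in resolvent bounds\\ for singular potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the worst-case growth of the semiclassical resolvent in $\R^d$, $d\ge3$, for short-range potentials with arbitrary $L^p$ singularities, down to the critical exponent $d/2$. For $d/2<p\le\min\{d-1,(d+2)/2\}$ the weighted resolvent norm is at most $\exp(h^{-\gamma-o(1)})$, where $\gamma=2p/(2p-d+1)$. An explicit real potential, singular along a circle, shows that $\gamma$ cannot be lowered. In particular the bound $\exp(h^{-d})$ holds for every $p>d/2$, and $d$ is the least exponent with this property. In the same range we find the optimal power of the $L^p$ norm of the potential in the three-ball inequality.
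\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper concerns the growth, as $h\to0$, of the resolvent of
$$P(h)=-h^2\Delta+V(x)$$
in $\R^d$, $d\ge3$, when the real-valued potential $V$ is unbounded. We assume only that
\begin{equation}\label{eq:V}
V\in L^p_{\rm loc}(\R^d),\qquad |V(x)|\le C|x|^{-\delta}\quad\mbox{for }|x|\ge R_0,
\end{equation}
where $p>d/2$ and $\delta>1$. Then $P(h)$ is self-adjoint, with form domain $H^1(\R^d)$. For fixed $E>0$ and $s>1/2$ we want to estimate
$$g_s^\pm(h,\varepsilon):=\log\left\|\langle x\rangle^{-s}(P(h)-E\pm i\varepsilon)^{-1}\langle x\rangle^{-s}\right\|_{L^2\to L^2}$$
uniformly in $0<\varepsilon<1$.

For smooth potentials Burq \cite{B} proved that
\begin{equation}\label{eq:burq}
g_s^\pm(h,\varepsilon)\le Ch^{-1}.
\end{equation}
This bound is optimal \cite{DDZ}, and Lipschitz regularity is enough for it \cite{D}. For bounded potentials with compact support \cite{KV}, \cite{S1}, or with $\delta>2$ \cite{GS}, one has
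\begin{equation}\label{eq:bounded}
g_s^\pm(h,\varepsilon)\le Ch^{-4/3}\log(h^{-1}).
\end{equation}
For bounded radial potentials Vodev \cite{V1} removed the logarithm from (\ref{eq:bounded}) and obtained exponents below $2$ for all $\delta>1$. The radial bounds were improved further in \cite{DGS}, \cite{V2}. Shapiro \cite{S2} reached the exponents of \cite{V1}, up to small losses, without symmetry. He also allowed a singularity $O(|x|^{-b})$, $b<2(\sqrt3-1)$, at the origin; see also \cite{O}. These proofs use radial weights centered at the singular point.

For general $V\in L^p$, $d/2\le p\le(d+1)/2$, the limiting absorption principle holds at each fixed $h$ by the work of Ionescu and Schlag \cite{IS} and of Koch and Tataru \cite{KT2}. It rests on the Fredholm alternative and gives no rate in $h$. We find the rate for the class (\ref{eq:V}). Set
$$\gamma=\frac{2p}{2p-d+1},\qquad p_d=\min\left\{d-1,\frac{d+2}{2}\right\}.$$
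Note that $p_d\ge(d+1)/2$, and that $2\le\gamma<d$ when $d/2<p\le p_d$.

\begin{Theorem}\label{T1}
Let $d\ge3$ and let $V$ satisfy (\ref{eq:V}) with $d/2<p\le p_d$. For every $\nu>0$ there is $h_0>0$ such that
\begin{equation}\label{eq:main}
g_s^\pm(h,\varepsilon)\le h^{-\gamma-\nu}
\end{equation}
for all $0<h\le h_0$ and $0<\varepsilon<1$.
\end{Theorem}

The exponent is attained by a potential which depends neither on $h$ nor on $E$. Let $\varrho(x)$ be the distance from $x$ to the circle $\{x_1^2+x_2^2=9/4,\ x_3=\dots=x_d=0\}$.

\begin{Theorem}\label{T2}
Let $d\ge3$, $d/2<p<\infty$, and
\begin{equation}\label{eq:ring}
V=-\frac{\varrho^{-(d-1)/p}}{\log(1/\varrho)}\quad\mbox{for }\varrho<1/4,\qquad V=0\quad\mbox{elsewhere}.
\end{equation}
Then $V\in L^p(\R^d)$, and for every $E>0$ there are $c>0$ and a sequence $h_n\to0$ such that
$$\liminf_{\varepsilon\to0}g_s^\pm(h_n,\varepsilon)\ge c\,h_n^{-\gamma}\left(\log(h_n^{-1})\right)^{-\gamma/2}.$$
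\end{Theorem}

\noindent
{\bf Remark 1.} Since (\ref{eq:V}) is preserved when $p$ is lowered, $g_s^\pm=o(h^{-d})$ for every $p>d/2$. By Theorem \ref{T2}, no exponent smaller than $d$ works for all such $p$. For $L^2$ singularities in $\R^3$ the sharp exponent is $2$.

\noindent
{\bf Remark 2.} The number $h_0$ depends on $V$ only through the constants in (\ref{eq:V}) and a bound for $\|V\|_{L^p(|x|<R_0)}$. Thus $V$ may depend on $h$.

\medskip

Behind Theorem \ref{T1} is a question of quantitative unique continuation. For solutions of $\Delta u=Wu$ with $W\in L^p$, $d/2<p\le d$, the estimates of Davey \cite{Da} (up to an arbitrarily small loss in the power), of Dehman, Ervedoza and Thabouti \cite{DET}, and of Caro, Ervedoza and Thabouti \cite{CET} involve the constant
\begin{equation}\label{eq:old}
\exp\Big(C\|W\|_{L^p}^{\frac{4dp}{(3d+2)(2p-d)}}\Big).
\end{equation}
Whether this power is optimal is listed as an open question in \cite{CET} and \cite{LT}. It tends to infinity as $p\to d/2$, and for $d=3$, $p=2$ it would give $48/11$ in place of $\gamma=2$. We show that the correct power is $\gamma/2$, which stays bounded. Write $B(x,r)$ for balls, $B_r=B(0,r)$, and $q=2p/(p-1)$.

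\begin{Theorem}\label{T3}
Let $d\ge3$, $d/2<p\le p_d$ and $\nu>0$. There is $C>0$ such that for every complex-valued $W\in L^p(B_3)$ and every solution $u\in H^1(B_3)$ of $\Delta u=Wu$,
\begin{equation}\label{eq:three}
\|u\|_{L^q(B_2)}\le C\exp\Big(C\|W\|_{L^p(B_3)}^{\frac{p}{2p-d+1}+\nu}\Big)\|u\|_{L^q(B_1)}^{\vartheta}\|u\|_{L^q(B_3)}^{1-\vartheta},
\end{equation}
where $\vartheta=1/41$. If $\nu<0$, then (\ref{eq:three}) fails for every $\vartheta\in(0,1)$, even for real $W$.
\end{Theorem}

The phase in our proof is built from the potential. Adapting the phase to the coefficients and to the solution is an idea of Wolff \cite{Wo} and of Koch and Tataru \cite{KT1}. Our phase has two parts. The first is an almost logarithmic potential of the measure $|W|^pdx$. It would suffice if the phase had no critical points, but its wells create them. The second part comes from the Hessian equation $\sigma_{d-1}(\psi'')=|W|^p$ and compensates for the loss near critical points.

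We do not prove a Carleman estimate for this phase. Instead we examine a point where the weighted solution is largest. Either an estimate with a linear weight gives a contradiction there, or a M\"obius transformation produces a counterexample at a smaller scale. The proof is then completed by descent.

We do not determine the exact form of the factor $h^{-\nu}$ in (\ref{eq:main}), nor the sharp exponent for $p>p_d$.

\section{Preliminaries}

In Sections 2--4 we fix $d/2<p\le p_d$ and put
$$\kappa=2p-d\in(0,\min\{2,d-2\}],\qquad q=\frac{2p}{p-1},\qquad q'=\frac{2p}{p+1}.$$
Then $\gamma=2p/(1+\kappa)$, $1/q'-1/q=1/p$ and $2<q<2d/(d-2)$. When a ball $B$ of radius $r$ is rescaled to the unit ball, a potential $W$ is multiplied by $r^2$, and $\int_B|W|^p$ becomes $r^\kappa\int_B|W|^p$. If $u\in H^1_{\rm loc}$ and $(\Delta-W)u=f$, then testing against $\zeta^2\bar u$ with a real $\zeta\in C_0^\infty$ gives
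\begin{equation}\label{eq:cacc}
\|\zeta\nabla u\|_2^2\lesssim\|u\nabla\zeta\|_2^2+\|W\|_{L^p({\rm supp}\,\zeta)}\|\zeta u\|_q^2+\|\zeta f\|_{q'}\|\zeta u\|_q.
\end{equation}

We first reduce Theorem \ref{T1} to an estimate for compactly supported functions. After a dilation we may assume that $R_0=1$. Put $\mathcal P=h^{-2}(P(h)-E\pm i\varepsilon)$.

\begin{lemma}\label{Lred}
Let $\nu>0$ and $M\ge h^{-2-\nu}$. Suppose that
\begin{equation}\label{eq:M}
\|u\|_q\le e^M\|\mathcal Pu\|_{q'}
\end{equation}
for all $u\in H^1(\R^d)$ supported in $B_4$ with $\mathcal Pu\in L^{q'}$. Then $g_s^\pm(h,\varepsilon)\le CM\log M$ for small $h$.
\end{lemma}

{\it Proof.} In the region $r=|x|>1$ we use the energy method of \cite{CV}, \cite{D}, \cite{GS}. Let $\lambda=\sqrt E/h$, $L=4M$, $\tau=\min\{1,\delta-1,2s-1\}$, and
$$b=(1+L^{-2}r^\tau)^{-1},\qquad \mu=r^2b^{2/\tau},\qquad \phi=\tfrac L2\log\mu,\qquad Z=\phi'^2-\phi''.$$
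Then $b'=-\tau b(1-b)/r$, $\mu'=2b\mu/r$ and $\phi'=Lb/r$. For $r\ge1$ we have $\mu\le L^{4/\tau}$ and $\mu'\gtrsim r^{-2s}$. Moreover $\mu Z=b^{2/\tau}(L^2b^2+Lb+\tau Lb(1-b))$, so that
\begin{equation}\label{eq:ext1}
|(\mu Z)'|\lesssim L^2(1-b)r^{-2}\mu'\le\mu',\qquad h^{-2}|V|\mu\lesssim\lambda^2\mu'.
\end{equation}
For $u_1\in C_0^\infty(\{r>1\})$ put $w=e^\phi r^{(d-1)/2}u_1$, $\tilde f=e^\phi r^{(d-1)/2}\mathcal Pu_1$, and
$$F(r)=\|w'\|^2-r^{-2}\langle\Lambda w,w\rangle+(\lambda^2+Z)\|w\|^2.$$
Here the norms are those of $L^2(\mathbb S^{d-1})$, and $\Lambda=-\Delta_{\mathbb S^{d-1}}+(d-1)(d-3)/4\ge0$. Since $\mu'\le2\mu/r$ and $4\mu\phi'=2L\mu'$, differentiation gives
$$(\mu F)'\ge(1+2L)\mu'\|w'\|^2+(\lambda^2\mu'+(\mu Z)')\|w\|^2+2\mu\,{\rm Re}\langle h^{-2}(V\pm i\varepsilon)w-\tilde f,w'\rangle.$$
We integrate, using (\ref{eq:ext1}) and $L\gg\lambda^2\gg1$, and get
$$\int\mu'(\|w\|^2+\|w'\|^2)\,dr\lesssim\int\mu\big(\|\tilde f\|+\varepsilon h^{-2}\|w\|\big)\|w'\|\,dr.$$
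By density this holds for all $u_1\in H^2$ supported in $\{r\ge3/2\}$.

Now let $\langle x\rangle^sf\in L^2$ and $u=\mathcal P^{-1}f$. Set
$$X=\|\langle x\rangle^sf\|_2^2+\varepsilon\|u\|_{H^1}^2,\qquad Y=\int_{r>3}r^{-2s}(|u|^2+|\partial_ru|^2)\,dx.$$
Take $u_1=(1-\chi_0)u$, where $\chi_0\in C_0^\infty(B_2)$ equals $1$ on $B_{3/2}$. We have $e^{2\phi}\le4^L$ for $r\le2$, $e^{2\phi}\gtrsim9^L$ for $r\ge3$, and $e^{2\phi}\le L^{CL}$ everywhere. The Cauchy--Schwarz inequality therefore gives
$$Y\lesssim L^2(4/9)^L\|u\|_{H^1(B_2)}^2+L^{CL}X.$$
Next apply (\ref{eq:M}) to $\chi_1u$, where $\chi_1\in C_0^\infty(B_4)$ is radial and equals $1$ on $B_3$. Together with (\ref{eq:cacc}) this yields
$$\|u\|^2_{H^1(B_2)}+\|u\|^2_{L^2(B_3)}\lesssim h^{-2}e^{2M}(X+Y).$$
Since $(4/9)^4e^2<1$, the last two inequalities imply $\|\langle x\rangle^{-s}u\|_2^2\le L^{CL}X$.

Finally, $\|u\|_q^2\le t\|\nabla u\|_2^2+t^{-C}\|u\|_2^2$ for small $t$, because $q<2d/(d-2)$. Hence the real and imaginary parts of $\langle\mathcal Pu,u\rangle$ give
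$$\|u\|_{H^1}^2\le h^{-C}(\|u\|_2^2+\|f\|_2^2),\qquad \varepsilon\|u\|_2^2\le\|\langle x\rangle^sf\|_2\|\langle x\rangle^{-s}u\|_2.$$
It follows that $\|\langle x\rangle^{-s}u\|_2\le L^{CL}\|\langle x\rangle^sf\|_2$.
\eproof

To prove (\ref{eq:M}) we must rule out the following objects. Let $L,m>0$ and $k\in\R^d$. A {\it quasimode with data $(L,k,m)$} consists of a complex-valued $W\in L^p(B_1)$ and a nonzero $u\in H^1(\R^d)$, supported in $\overline B_1$, such that
$$\int_{B_1}|W|^p\le m,\qquad \|e^{k\cdot x}(\Delta-W)u\|_{q'}\le e^{-L}\|e^{k\cdot x}u\|_q.$$
The next lemma follows from a variant of the estimate of Kenig, Ruiz and Sogge \cite{KRS}.

\begin{lemma}\label{Llin}
There are $L_1,c,c_1>0$ such that the data of every quasimode with $L\ge L_1$ satisfy
$$m\ge c\langle k\rangle^\kappa(\log(2+|k|))^{-p}\ge c_1.$$
\end{lemma}

{\it Proof.} By H\"older's inequality it is enough to show that
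\begin{equation}\label{eq:krs}
\|e^{k\cdot x}u\|_q\lesssim\langle k\rangle^{-\kappa/p}\log(2+|k|)\,\|e^{k\cdot x}\Delta u\|_{q'}.
\end{equation}
For $|k|\le2$ this follows from Sobolev's inequality. For $R=|k|>2$ we rotate and dilate. We must then prove that $\|w\|_q\lesssim\log R\,\|f\|_{q'}$ when $w$ is supported in $\overline B_R$ and $\hat f=a\hat w$, where $a(\xi)=|\xi|^2-1+2i\xi_1$.

For $t\le1/4$ let $\Pi_t$ be the Fourier projection onto $\{|a|\le t\}$. On this set $|\xi_1|+||\xi'|-1|\lesssim t$. The Stein--Tomas theorem for $\mathbb S^{d-2}\subset\R^{d-1}$ and Bernstein's inequality in $x_1$ give $\|\Pi_t\|_{2\to2d/(d-2)}\lesssim t^{1/2+1/d}$. By interpolation and duality,
$$\|\Pi_t\|_{2\to q}=\|\Pi_t\|_{q'\to2}\lesssim t^{(d+2)/(4p)}\le t^{1/2}.$$
Hence $\|(\Pi_t-\Pi_{t/2})w\|_q\lesssim\|f\|_{q'}$. The same bound holds for $(1-\Pi_{1/4})w$, since $H^1\subset L^q$ and $|a|\gtrsim\langle\xi\rangle^2$ where $|a|\ge1/4$. Finally $\|\Pi_tw\|_q\lesssim t^{1/2}\|w\|_2\lesssim t^{1/2}R\|w\|_q$, which is absorbed when $t$ is a small multiple of $R^{-2}$. Summing $O(\log R)$ dyadic pieces gives (\ref{eq:krs}).
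\eproof

Quasimodes arise at maximum points of weighted solutions. For $0<a<1$ we call a real $C^3$ function $\phi$ {\it $a$-admissible at $x$} if $|\phi''|+|\phi'''|\le1/a$ on its domain, $|\nabla\phi(x)|\ge a$, and
$$\phi''(x)(n,n)+\phi''(x)(e,e)\ge a$$
for $n=\nabla\phi(x)/|\nabla\phi(x)|$ and all unit vectors $e\perp n$. The last inequality is H\"ormander's pseudoconvexity condition.

\begin{lemma}\label{Lcon}
For $0<a<1$ there are $c,t>0$, and for $b\ge1$ there is $T_0=T_0(a,b)$, with the following property. Let $T\ge T_0$ and $T^{-b}\le\rho\le T^{-1}$. Let $\phi\in C^3(B_2)$ be $a$-admissible at $0$, with $T\rho|\nabla\phi(0)|\le1$. Let $u\in H^1(B_2)$, $\int_{B_2}|W|^p\le T^b$, $\int_{B_1}|W|^p\le m$, and $f=(\Delta-W)u\in L^{q'}(B_2)$. Suppose that for all $x\in B_1$
\begin{equation}\label{eq:contact}
e^{T\phi(x)}\left(\|u\|_{L^q(B(x,\rho))}+e^T\|f\|_{L^{q'}(B(x,\rho))}\right)\le2e^{T\phi(0)}\|u\|_{L^q(B_\rho)}\ne0.
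\end{equation}
Then there is a quasimode with data $(cT,\ tT\nabla\phi(0),\ m)$.
\end{lemma}

{\it Proof.} We may assume that $\phi(0)=0$, $\|u\|_{L^q(B_\rho)}=1$, and that $\xi=\nabla\phi(0)$ is a positive multiple of $e_1$. Let $A=\phi''(0)$, and define $z\in\R^d$ by $2|\xi|z_1=a/2-A_{11}$ and $2|\xi|z_j=-A_{1j}$ for $j\ge2$. Both $|z|$ and $|\xi||z|^2$ are bounded in terms of $a$. The M\"obius transformation
$$\Theta(x)=\frac{x+z|x|^2}{1+2z\cdot x+|z|^2|x|^2}=x+z|x|^2-2(z\cdot x)x+O(|z|^2|x|^3)$$
satisfies, with $x'=(0,x_2,\dots,x_d)$,
$$\phi(x)-\xi\cdot\Theta(x)=\tfrac a4x_1^2+\tfrac12A(x',x')+\tfrac12\left(A_{11}-\tfrac a2\right)|x'|^2+O(|x|^3)\ge\tfrac a8|x|^2$$
for small $|x|$. Fix $t=t(a)$ small, and put $\Psi(y)=\Theta^{-1}(ty)$ and $k=tT\xi$. Then $\Psi$ maps $B_2$ into $B_{1/2}$, its conformal factor $J$ lies in $[t/2,2t]\subset(0,1]$, and
\begin{equation}\label{eq:gauss}
k\cdot y\le T\phi(\Psi(y))-c(a)T|y|^2,\qquad y\in B_2.
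\end{equation}
Put $\tilde u=J^{(d-2)/2}u\circ\Psi$, $\tilde f=J^{(d+2)/2}f\circ\Psi$ and $\widetilde W=J^2W\circ\Psi$. By the conformal covariance of the Laplacian, $(\Delta-\widetilde W)\tilde u=\tilde f$. Also $\int_{B_2}|\widetilde W|^p\le m$, because $J^\kappa\le1$.

The function $T\phi$ has bounded oscillation on balls of radius $\rho$. Summing (\ref{eq:contact}) over $O(\rho^{-d})$ balls and using (\ref{eq:gauss}), we find for $T\ge T_0$ that
$$\|e^{k\cdot y}\tilde u\|_{L^q(B_2\setminus B_{1/4})}+\|e^{k\cdot y}\tilde f\|_{L^{q'}(B_2)}\le e^{-3cT},\qquad\|e^{k\cdot y}\tilde u\|_{L^q(B_{1/4})}\gtrsim1,$$
with $c=c(a)>0$. Since $|k|\le T^b$, (\ref{eq:cacc}) gives $\|e^{k\cdot y}\nabla\tilde u\|_{L^2(B_1\setminus B_{1/2})}\le e^{-2cT}$. The required quasimode is $(\widetilde W,\chi\tilde u)$, where $\chi\in C_0^\infty(B_1)$ equals $1$ on $B_{1/2}$.
\eproof

\section{Construction of the phase}

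For a symmetric matrix $A$ with eigenvalues $\lambda_1\le\dots\le\lambda_d$ put
$$\G(A)=\lambda_1+\lambda_2,\qquad\N(A)=\max\{0,-\lambda_1\}.$$
The function $\G$ is the minimum of the traces of $A$ on two-dimensional subspaces, so it is superadditive. The function $\N$ is subadditive. If $\G(A)\ge0$, then ${\rm tr}\,A\ge\G(A)$. Given $0<\eta\le1/2$, we also consider the condition
\begin{equation}\label{eq:cone}
A(e,e)+\frac{1-\eta}{d-1}\big({\rm tr}\,A-A(e,e)\big)>0\quad\mbox{for all unit vectors }e.
\end{equation}
If $\varphi''$ satisfies (\ref{eq:cone}) on $\overline{B(x,R)}$, then
\begin{equation}\label{eq:holder}
\varphi(y)-\varphi(x)\le\Big(\frac{|y-x|}{R}\Big)^\eta\Big(\sup_{B(x,R)}\varphi-\varphi(x)\Big),\qquad|y-x|\le R.
\end{equation}
Indeed, (\ref{eq:holder}) holds at the center and on the boundary. The difference of its two sides has no other local maximum, because the left side of (\ref{eq:cone}) is monotone in $A$ and vanishes for the Hessian of $|y-x|^\eta$ when $e$ is radial. This is the comparison argument of \cite[Theorem 2.7]{TW}.

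Let $\sigma_j(A)$ be the $j$-th elementary symmetric function of the eigenvalues. A smooth function $\psi$ is {\it $(d-1)$-convex} if $\sigma_j(\psi'')\ge0$ for $1\le j\le d-1$. We use three known results.

\begin{itemize}
\item[(H1)] If $F$ is smooth and positive on a closed ball, there is a smooth $(d-1)$-convex solution of $\sigma_{d-1}(\psi'')=F$ which vanishes on the boundary \cite{CNS}.
\item[(H2)] This solution satisfies $\|\psi\|_\infty^{d}\le C\int|\psi|F$, and hence $\|\psi\|_\infty^{d-1}\le C\int F$, with $C$ depending only on the ball. This is the Hessian Sobolev inequality in the case $d-1>d/2$ \cite[Section 5]{Wa}.
\item[(H3)] If $\psi\le0$ is $(d-1)$-convex in $B_2$, then $\int_{B_1}\sigma_{d-1}(\psi'')\le C(\int_{B_2}|\psi|)^{d-1}$ \cite[Theorem 3.1]{TW}.
\end{itemize}

Let $A$ be the Hessian of the solution in (H1) at some point. Its eigenvalues lie in the open G{\aa}rding cone of $\sigma_{d-1}$, so $\lambda_2>0$. If $\lambda_1<0$, then $\sigma_{d-1}(A)>0$ means that $1/|\lambda_1|>\sum_{j\ge2}1/\lambda_j$. This has two consequences. First, $|\lambda_1|<(d-1)^{-2}\sum_{j\ge2}\lambda_j$, so (\ref{eq:cone}) holds. Second, since $d\ge3$, we have $\lambda_2-|\lambda_1|\ge|\lambda_1|\lambda_2/\lambda_3\ge\lambda_1^2/\lambda_3$. Thus, whatever the sign of $\lambda_1$, the matrix $A$ satisfies (\ref{eq:cone}) and
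\begin{equation}\label{eq:gap}
\G(A)>0,\qquad\N(A)^2\le\G(A)\,{\rm tr}\,A.
\end{equation}

Let $\m$ be the sum of Lebesgue measure on $[-4,4)^d$ and a positive measure on $B_1$ of mass at most $1$. Let $0<r_1<1$, let $\theta>0$ be small, and let $0<r_*\le\theta^{1/d}$. Denote by $\mathcal Q$ the family of dyadic cubes $Q$ with side $\ell_Q\in[r_*,1]$ and $\m(Q)\ge\theta$. Let $y_Q$ be the center of $Q$, and put
$$\varrho_Q(x)=(|x-y_Q|^2+\ell_Q^2)^{1/2},\qquad a_Q=\m(Q)\ell_Q^\eta,$$
$$H=1+\sum_{Q\in\mathcal Q}a_Q\varrho_Q^{\eta-2},\qquad\ell=\min_{Q\in\mathcal Q}\varrho_Q.$$
In this section $c$, $C$ and $C_0$ depend only on $d$ and $\eta$, while $C'$ may also depend on $r_1$. Summing over the dyadic scales gives $\sum a_Q\le C$. Since $\m$ dominates Lebesgue measure, on $B_4$ we have
\begin{equation}\label{eq:ell}
r_*\le\ell\le C\theta^{1/d}\le1/100.
\end{equation}
Each $\varrho_Q$ is $1$-Lipschitz, so $H$ and $\ell$ vary by a bounded factor on $B(x,\ell(x)/2)$. We write $\av_B$ for the mean over $B$.

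\begin{prop}\label{Pphase}
There is $\varphi\in C^\infty(\overline B_4)$ with $|\varphi|\le1/10$ and the following properties.
\begin{itemize}
\item[(i)] The Hessian $\varphi''$ satisfies (\ref{eq:cone}), and $\Delta\varphi\ge\G(\varphi'')\ge cH$.
\item[(ii)] $|\nabla\varphi|\le C'/r_*$ and $|\varphi''|+\ell|\varphi'''|\le C'H$.
\item[(iii)] For every ball $B\subset B_4$,
\begin{equation}\label{eq:A1}
\big(\av_B\N(\varphi'')\big)^2\le C_0\,\inf_B\G(\varphi'')\cdot\av_B\Delta\varphi.
\end{equation}
\item[(iv)] Let $x\in B_2$ and $r\le1/100$. Everywhere on $B(x,r)$,
\begin{align}
H&\ge c\,r^{4\eta-2}\big(\m(B(x,5r))+\theta\big)&&\mbox{if }r\ge\ell(x)^{1+\eta},\label{eq:log}\\
\Delta\varphi&\ge c\,r^\eta\big(r^{-d}\m(B(x,5r))\big)^{1/(d-1)}&&\mbox{if }r\ge r_1.\label{eq:hess}
\end{align}
\end{itemize}
\end{prop}

{\it Proof.} Let $\m_1$ be the convolution of $\m$ with a nonnegative mollifier supported in $B_{r_1}$. Let $\psi$ be given by (H1) on $\overline B_8$ with $F=1+\m_1$. By (H2), $|\psi|\le C$. Since $\psi$ is subharmonic, it follows that $\int_{B_6}\Delta\psi\le C$. Choose $\chi\in C_0^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Set
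$$\mathcal K_0(x)=(|x|^2+r_1^2)^{(\eta-d)/2},\qquad\mathcal K=\chi\mathcal K_0,$$
$$\varphi=c_0\Big(|x|^2+\sum_{Q\in\mathcal Q}a_Q\varrho_Q^\eta+\mathcal K*\psi\Big).$$
As $\|\mathcal K\|_1\le C$, we can choose $c_0=c_0(d,\eta)>0$ so that $|\varphi|\le1/10$ on $\overline B_4$.

The Hessian of $\varrho_Q^\eta$ equals $\eta\varrho_Q^{\eta-2}(I-(2-\eta)z\otimes z)$ with $|z|<1$. It satisfies (\ref{eq:cone}), and the value of $\G$ on it is at least $\eta^2\varrho_Q^{\eta-2}$. Hence $\varphi''$ satisfies (\ref{eq:cone}), and
$$\G(\varphi'')\ge cG,\qquad\mbox{where }G=H+\mathcal K*\G(\psi'').$$
This proves (i). The derivatives of $\mathcal K*\psi$ of order at most three are bounded by $C'$, which gives (ii).

By (\ref{eq:gap}) and the Cauchy--Schwarz inequality,
$$\N(\varphi'')\lesssim H+\big(\mathcal K*\G(\psi'')\big)^{1/2}(\mathcal K*\Delta\psi)^{1/2}\lesssim(G\Delta\varphi)^{1/2}.$$
So (iii) follows once we know that $\av_BG\le C\inf_BG$. For fixed $0<b<d$, the functions $(|x-y|^2+t^2)^{-b/2}$ satisfy this inequality uniformly in $y$, $t$ and $B$; it is Muckenhoupt's $A_1$ condition. It is preserved by positive superpositions, so it holds for $H+\mathcal K_0*(1_{B_6}\G(\psi''))$. This function is comparable to $G$ on $B_4$, because $0\le\mathcal K_0-\mathcal K\le1$, $\int_{B_6}\G(\psi'')\le C$ and $H\ge1$.

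To prove (\ref{eq:log}), let $R=\max\{r,\ell(x)\}$, so that $R\le r^{1-\eta}$. Consider the dyadic cubes with side in $[R,2R)$. One of them contains the cube at which the minimum $\ell(x)$ is attained. It has mass at least $\theta$ and meets $B(x,5R)$. Hence the heaviest of those which meet $B(x,5R)$ belongs to $\mathcal Q$ and has mass at least $c(\m(B(x,5R))+\theta)$. Its term in $H$ gives (\ref{eq:log}), since $R^{2\eta-2}\ge r^{4\eta-2}$.

To prove (\ref{eq:hess}), let $D=\av_{B(x,24r)}\Delta\psi$. Since $r\ge r_1$, we have $\mathcal K*\Delta\psi\ge cr^\eta D$ on $B(x,r)$. The inequality $\sigma_2(\psi'')\ge0$ gives $|\psi''|\le\Delta\psi$. By Poincar\'e's inequality there is an affine function $l$ with $\av_{B(x,24r)}|\psi-l|\le Cr^2D$. By subharmonicity, $\psi-l\le Cr^2D$ on $B(x,12r)$. Applying (H3), after rescaling, to $\psi-l-Cr^2D$, we obtain
$$\m(B(x,5r))\le\int_{B(x,6r)}\sigma_{d-1}(\psi'')\le Cr^dD^{d-1}.$$
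\eproof

The phase $\varphi$ need not be admissible with a uniform constant. The next proposition shows that it can be replaced by an admissible one at any scale below which its slope decreases.

\begin{prop}\label{Pzoom}
There is $a=a(d,\eta,C_0)\in(0,1/2)$ with the following property. Let $\varphi\in C^\infty(\overline B_{30})$ satisfy (\ref{eq:cone}), $\G(\varphi'')\ge0$, and (\ref{eq:A1}) for $B=B_5$. Suppose that $\varphi(0)=0$ and
\begin{equation}\label{eq:growth}
\sup_{B_1}\varphi=1,\qquad\sup_{B_{30}}\varphi\le30^4,\qquad\sup_{B_t}\varphi\le t^{1+\eta}\quad\mbox{for }a\le t\le1.
\end{equation}
Let $v:\overline B_5\to[-\infty,\infty)$ be continuous, with $v(0)=0$ and $v+\varphi\le0$. Then $|\varphi|\le1/a$ on $B_5$, and there are $x_1\in\overline B_3$ and $\phi\in C^3(B(x_1,2a))$ such that $\phi$ is $a$-admissible at $x_1$, $|\phi|+|\nabla\phi|\le1/a$, $v(x_1)\ge-1/a$, and
$$v+\phi\le v(x_1)+\phi(x_1)\quad\mbox{on }B(x_1,a).$$
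\end{prop}

{\it Proof.} Apply (\ref{eq:holder}) with $x\in\overline B_6$ and $R=24$. The choice $y=0$ bounds $\varphi(x)$ from below. General $y\in\overline B_6$ then give a uniform bound for $\varphi$ in $C^\eta(\overline B_6)$. Since $\varphi$ is subharmonic, we also get $\int_{B_5}\Delta\varphi\le C$.

Suppose that the proposition fails for $a=1/j$, with functions $\varphi_j$ and $v_j$. Passing to a subsequence, we may assume that $\varphi_j\to\varphi_\infty$ uniformly on $\overline B_6$, and that the numbers $b_j=\inf_{B_5}\G(\varphi_j'')$ either stay above some $b>0$ or tend to $0$. In each case we show that the conclusion holds for large $j$ with a constant $a$ independent of $j$, which is a contradiction.

Suppose first that $b_j\ge b$. Let $\phi_0$ be the mollification of $\varphi_\infty$ at a scale $t<1/2$, minus $b|x|^2/8$. Then $\Delta\phi_0\ge\G(\phi_0'')\ge b/2$ on $B_4$. If $t$ is small and $j$ is large, then
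$$\left|\phi_0(x+y)-\varphi_j(x)+b|x|^2/8\right|\le b/100\quad\mbox{for }|x|\le2,\ |y|\le t.$$
Let $(x_1,y_1)$ maximize $v_j(x)+\phi_0(x+y)$ over this set. Comparison with $(0,0)$ shows that $|x_1|\le1/2$ and that $v_j(x_1)$ is bounded below. As $\Delta\phi_0>0$, we have $|y_1|=t$. The subharmonic function $y\mapsto\phi_0(x_1+y)-b|y|^2/(4d)$ attains its maximum over $\overline B_t$ on the boundary, hence at $y_1$. Its radial derivative there is nonnegative, so $|\nabla\phi_0(x_1+y_1)|\ge bt/(2d)$. Thus $\phi=\phi_0(\cdot+y_1)$ has the required properties.

Suppose now that $b_j\to0$. By (\ref{eq:A1}), $\N(\varphi_j'')\to0$ in $L^1(B_5)$, so $\varphi_\infty$ is convex on $B_5$. By (\ref{eq:growth}), $\varphi_\infty(x)\le|x|^{1+\eta}$ on $\overline B_1$, and $\varphi_\infty(0)=0$. Convexity then forces $\varphi_\infty\ge0$ on $B_5$. There is also a point $z$ with $|z|=1$ and $\varphi_\infty(z)=1$. Choose $0<t<1/2$ such that $\varphi_\infty\ge1/2$ on $\overline{B(z,t)}$, and put
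$$\phi(x)=\frac{t}{4|x-z|},\qquad t\le|x-z|\le2.$$
The gradient of $\phi$ does not vanish, and $\phi''(n,n)+\phi''(e,e)=t/(4|x-z|^3)>0$. We have $v_j+\phi\le\phi-\varphi_\infty+o(1)$. The continuous function $\phi-\varphi_\infty$ is at most $t/8$ on both boundary spheres, whereas $v_j(0)+\phi(0)=t/4$. Hence $v_j+\phi$ attains its maximum over the annulus at a point $x_1$ whose distance from the boundary is bounded below, and $v_j(x_1)\ge-1/4$.
\eproof

\section{Bounding $M$ for $L^p$ potentials}

The upper bounds in Theorems \ref{T1} and \ref{T3} are consequences of the following statement.

\begin{prop}\label{Pmain}
Let $0<\nu\le1/4$, $\beta=1+\kappa-2\nu$ and $K>0$. There is $\delta_0>0$ such that no quasimode has data $(L,k,\delta_0L^\beta)$ with $L\ge L_1$ and $|k|\le KL$.
\end{prop}

{\it Proof.} Let $\eta=\kappa\nu/(100d)$, and let $a$ be the constant of Proposition \ref{Pzoom} for the $C_0$ of Proposition \ref{Pphase}. We may assume that $K\ge K_0$, where $K_0$ depends only on $a$ and is specified in Case 2 below. We will choose a small $r_0>0$, and then a large $L_2$. The constants $c,C$ depend only on $d,p,\nu,K$. The constants $c',C'$ may also depend on $r_0$.

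We will show that if $\delta_0\le1$ and a quasimode as in the statement exists with $L\ge L_2$, then one exists with $L$ replaced by some $L'\in[L_1,L/2]$, with the same $K$ and $\delta_0$. The number $L_2$ will not depend on $\delta_0$. After finitely many steps we then reach $L_1\le L<L_2$. This contradicts Lemma \ref{Llin} if $\delta_0$ is chosen so that $\delta_0L_2^\beta<c_1$.

So let $(W,u)$ be such a quasimode, with $L$ large. Extend $W$ by zero, and put $f=(\Delta-W)u$ and $m=\delta_0L^\beta\le L^3$. We apply Proposition \ref{Pphase} with
$$\m=\big(m^{-1}|W|^p+1_{[-4,4)^d}\big)dx,\qquad\theta=L^{\nu-1},\qquad r_*=L^{-4/\kappa},\qquad r_1=r_0^{1/\eta}.$$
We add $k\cdot x/L$ to the resulting phase and call the sum $\varphi$. Properties (i)--(iv) still hold. Put
$$\rho=r_*^4,\qquad v(x)=L^{-1}\log\|u\|_{L^q(B(x,\rho))}.$$
The function $v+\varphi$ attains its maximum over $\overline B_4$ at a point $x_0\in B_2$. Normalize $\|e^{k\cdot x}u\|_q=1$. Covering $B_1$ by balls of radius $\rho$ shows that $e^{L(v+\varphi)(x_0)}\ge c\rho^de^{-L/10}$. Therefore, for $x\in B_3$,
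\begin{equation}\label{eq:f}
e^{L\varphi(x)}\|f\|_{L^{q'}(B(x,\rho))}\le Ce^{-9L/10}\le e^{-L/2}e^{L(v+\varphi)(x_0)}.
\end{equation}

\medskip\noindent{\it Choice of a scale.} From now on $\ell=\ell(x_0)$ and $H=H(x_0)$. By (\ref{eq:ell}), $\ell\to0$ as $L\to\infty$, so we may assume that $\ell\le r_0$. Put
$$S(t)=\sup_{B(x_0,t)}\varphi-\varphi(x_0),\qquad\omega(t)=t^{1+\eta}(1+t/r_0)^2.$$
By the maximum principle and by (\ref{eq:holder}),
\begin{equation}\label{eq:S}
ct^2\le\frac{t^2}{2d}\inf_{B(x_0,t)}\Delta\varphi\le S(t)\le Ct^\eta,\qquad0<t\le1.
\end{equation}
Let $r$ maximize $S/\omega$ on $[\ell^{1+\eta},1]$. Comparison with $t=r_0$ gives
$$cr_0^{1-\eta}\le S(r)/\omega(r)\le Cr_0^2r^{-3},$$
and hence
\begin{equation}\label{eq:r}
r\le Cr_0^{1/3},\qquad S(r)\ge cr_0r^{1+\eta}.
\end{equation}
In particular $r$ and $S(r)$ are as small as we wish if $r_0$ is small. Since $r\ge r_*^2$, we have $r^\eta\ge L^{-\nu/30}$. By (\ref{eq:log}) and (\ref{eq:S}), both $T=LHr^2$ and $T=LS(r)$ satisfy
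\begin{equation}\label{eq:T}
L^{\nu/2}\le T\le Cr^\eta L\le L/2.
\end{equation}

We will apply Lemma \ref{Lcon} with one of these values of $T$, after rescaling a ball of radius $r$ or $ar$ to the unit ball. The rescaled $\rho$ lies between $r_*^4$ and $r_*^2/a$, and $r_*\le L^{-2}$. By (\ref{eq:T}), the conditions $T^{-b}\le\rho\le T^{-1}$ and $\int|W|^p\le T^b$ of that lemma therefore hold with some $b=b(\kappa,\nu)$. Moreover $T\to\infty$ as $L\to\infty$.

\medskip\noindent{\it Case 1: $ar\le\ell^{1+\eta}$.} We show that this case cannot occur for large $L$. Here $\ell/r\to\infty$ as $L\to\infty$. By (i) and (\ref{eq:S}), $S(\ell/2)\ge cH\ell^2$. The maximality of $r$ then gives
$$S(r)\ge cHr^2(\ell/r)^{1-\eta}.$$
On the other hand, (ii) gives $S(r)\le|\xi|r+C'Hr^2$, where $\xi=\nabla\varphi(x_0)$. So for large $L$ we have $|\xi|\ge S(r)/(2r)$. With (\ref{eq:r}) this yields
\begin{equation}\label{eq:xi}
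|\xi|\ge Hr,\qquad|\xi|\ge c'r^\eta\ge c'L^{-\nu/30}.
\end{equation}
By (i), (ii) and (\ref{eq:xi}), the function $\phi(y)=\varphi(x_0+ry)/(Hr^2)$, $y\in B_2$, is $c'$-admissible at $0$. Take $T=LHr^2$. The condition (\ref{eq:contact}) follows from the choice of $x_0$, (\ref{eq:f}) and (\ref{eq:T}). The condition on the gradient reads $L|\xi|\rho\le1$, and it holds by (ii). Lemma \ref{Lcon} gives a quasimode with data
$$\big(c'T,\ c'Lr\xi,\ r^\kappa m\,\m(B(x_0,r))\big),$$
where the two constants $c'$ need not be equal.

If $r<r_*$, the last entry is $O(L^{-1})$, which contradicts Lemma \ref{Llin}. Let $r\ge r_*$. A dyadic cube $Q$ with side in $[r,2r)$ which meets $B(x_0,r)$ has $\varrho_Q(x_0)\le Cr<\ell$. It is therefore not in $\mathcal Q$, so $\m(Q)<\theta$. Hence $\m(B(x_0,r))\le C\theta$, and Lemma \ref{Llin} gives
$$r^\kappa m\theta\ge c'(Lr|\xi|)^\kappa(\log L)^{-p}.$$
By (\ref{eq:xi}) and $\kappa\le2$, we get $m\ge c'L^{1+\kappa-\nu-\nu/15}(\log L)^{-p}$. For large $L$ this contradicts $m\le L^{1+\kappa-2\nu}$.

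\medskip\noindent{\it Case 2: $ar>\ell^{1+\eta}$.} Write $S=S(r)$ and $T=LS$. The functions
$$\frac{\varphi(x_0+ry)-\varphi(x_0)}{S},\qquad\frac{v(x_0+ry)-v(x_0)}{S}$$
satisfy the hypotheses of Proposition \ref{Pzoom}. Indeed, (\ref{eq:cone}) and (\ref{eq:A1}) are invariant under this rescaling, and (\ref{eq:growth}) follows from the inequality $S(tr)/S\le\omega(tr)/\omega(r)$ for $a\le t\le30$. Let $y_1$ and $\phi$ be the point and the function given by the proposition, and put $x_1=x_0+ry_1$.

We have $v(x_1)\ge v(x_0)-S/a$, and $\varphi\ge\varphi(x_0)-S/a$ on $B(x_0,5r)$. So (\ref{eq:f}) implies
$$\|f\|_{L^{q'}(B(x,\rho))}\le e^{-L/2+2T/a}\|u\|_{L^q(B(x_1,\rho))},\qquad x\in B(x_0,5r).$$
Rescale $B(x_1,ar)$ to the unit ball. The phase becomes $\phi(y_1+a\,\cdot)$, which is $a^3$-admissible at $0$ and has gradient at most $1$. If $r_0$ is so small that $(1+4/a)S\le1/2$, then (\ref{eq:contact}) holds. Lemma \ref{Lcon} gives a quasimode with data $(L',k',m')$, where
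$$L'=c_2LS,\qquad|k'|\le K_0L',\qquad m'=m\,r^\kappa\m(B),\qquad B=B(x_0,5r).$$
The constants $c_2$ and $K_0$ depend only on $a$. In particular they do not depend on $K$ or $r_0$. By (\ref{eq:T}), $L_1\le L'\le L/2$ if $r_0$ is small and $L$ is large.

It remains to prove that $m'\le\delta_0L'^\beta$, that is, $r^\kappa\m(B)\le(c_2S)^\beta$. In view of (\ref{eq:r}), this holds for small $r_0$ provided that
\begin{equation}\label{eq:gain}
r^\kappa\m(B)\le Cr^\eta S^\beta.
\end{equation}
By (\ref{eq:log}) and (\ref{eq:S}), $\m(B)\le Cr^{-4\eta}S$. If $S\ge r^{1/2}$, it follows that
$$r^\kappa\m(B)\le Cr^{\kappa/2-4\eta}S^{1+\kappa}\le Cr^\eta S^\beta.$$
If $r^{1+3\eta}\le S\le r^{1/2}$, it follows that
$$r^\kappa\m(B)\le Cr^{-10\eta}S^{1+\kappa}\le Cr^{\nu-10\eta}S^\beta\le Cr^\eta S^\beta.$$
Finally, let $S\le r^{1+3\eta}$. Then (\ref{eq:r}) gives $r^{2\eta}\ge cr_0\ge r_0^2$, so $r\ge r_1$ and (\ref{eq:hess}) applies. With (\ref{eq:S}) it gives
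$$\m(B)\le Cr^{1-d\eta}(S/r)^{d-1}\le Cr^{1-d\eta}(S/r)^{1+\kappa},$$
because $S\le r$ and $\kappa\le d-2$. Hence $r^\kappa\m(B)\le Cr^{2\nu-d\eta}S^\beta\le Cr^\eta S^\beta$. This proves (\ref{eq:gain}).
\eproof

{\it Proof of Theorem \ref{T1}.} Proposition \ref{Pmain} with $k=0$ shows that
$$\|u\|_q\le\exp\Big(C\big(1+\|W\|_{L^p(B_1)}\big)^{p/\beta}\Big)\|(\Delta-W)u\|_{q'}$$
for $u\in H^1$ supported in $\overline B_1$. The potential $h^{-2}(V-E\pm i\varepsilon)$ has norm $O(h^{-2})$ in $L^p(B_4)$. After a dilation we obtain (\ref{eq:M}) with $M=Ch^{-2p/\beta}$. Since $2p/\beta>\gamma\ge2$, Lemma \ref{Lred} applies. The theorem follows because $2p/\beta\to\gamma$ as $\beta\to1+\kappa$.
\eproof

{\it Proof of the inequality (\ref{eq:three}).} Let $T\ge N:=C(1+\|W\|_{L^p(B_3)})^{p/\beta}$ with $C$ large, and let $\rho=T^{-2}$. Consider the function $e^{T/|x|}\|u\|_{L^q(B(x,\rho))}$ on $1/2\le|x|\le2.9$. Suppose that it attains a positive maximum at a point $x_1$ with $0.9\le|x_1|\le2.5$. The phase $1/|x|$ is admissible there, with a uniform constant. Lemma \ref{Lcon}, applied on $B(x_1,1/10)$, then gives a quasimode which is excluded by Proposition \ref{Pmain}.

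Hence the maximum is at most $e^{2T}A_1+e^{2T/5}A_3$, where $A_j=\|u\|_{L^q(B_j)}$. The weight is at least $e^{T/2}$ on $B_2$. Covering $B_2\setminus B_{1/2}$ by $O(T^{2d})$ balls, we get
$$A_2\le e^{2T}A_1+e^{-T/20}A_3.$$
Now take $T=N+\frac{20}{41}\log(A_3/A_1)$, or let $T\to\infty$ if $A_1=0$, and choose $\beta$ close to $1+\kappa$.
\eproof

\section{Bounding the resolvent from below}

{\it Proof of Theorem \ref{T2}.} Put $\alpha=(d-1)/p<2$, so that $\gamma=2/(2-\alpha)$. The potential (\ref{eq:ring}) belongs to $L^p$ because $\int_0^{1/4}t^{-1}|\log t|^{-p}dt<\infty$. For $0<t\le1/4$ we have
\begin{equation}\label{eq:form}
\int_{B_3}|V||u|^2\le C\big(t^{2-\alpha}\|\nabla u\|_2^2+t^{-\alpha}\|u\|_2^2\big).
\end{equation}
On $\{\varrho\ge t\}$ this is clear. On $\{\varrho<t\}$ we use the inequalities of H\"older and Sobolev on the $(d-1)$-dimensional discs normal to the circle, rescaled to unit size. They apply because $|y|^{-\alpha}\in L^b_{\rm loc}(\R^{d-1})$ for some $b>(d-1)/2$.

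Let $\varsigma$ be the polar angle in the $(x_1,x_2)$-plane. For a large integer $n$, let $\mathcal H_n\subset H_0^1(B_3)$ consist of the functions whose dependence on $\varsigma$ is $e^{in\varsigma}$. They satisfy
\begin{equation}\label{eq:ang}
\|\nabla u\|_2\ge\frac n3\|u\|_2.
\end{equation}
Since $V$ does not depend on $\varsigma$, the Dirichlet realization of $P(h)$ in $B_3$ has a lowest eigenvalue $E_n(h)$ in this symmetry class. It is concave in $h^2$, hence continuous.

The test function $e^{in\varsigma}\chi(n\varrho)$, with $0\ne\chi\in C_0^\infty(1/2,1)$, shows that
$$E_n(h)\le Ch^2n^2-cn^\alpha/\log n.$$
On the other hand, (\ref{eq:form}) with $t=1/n$ and (\ref{eq:ang}) show that $E_n(h)\ge n^\alpha$ when $h^2$ is a large multiple of $n^{\alpha-2}$. So there is $h_n$ with $E_n(h_n)=E$ and
$$cn^{\alpha-2}/\log n\le h_n^2\le Cn^{\alpha-2}.$$
Consequently $h_n\to0$, $nh_n\to\infty$, and
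\begin{equation}\label{eq:n}
n\ge c\,h_n^{-\gamma}\left(\log(h_n^{-1})\right)^{-\gamma/2}.
\end{equation}

Let $u_n\in\mathcal H_n$ be a corresponding eigenfunction, with $\|u_n\|_2=1$. We estimate its decay by Agmon's method. The function $\zeta=(e^{n(\varrho-1/4)/10}-1)_+$ vanishes on the support of $V$, and $|\nabla\zeta|\le n(\zeta+1)/10$. Testing the equation against $\zeta^2\bar u_n$ gives
$$\|\nabla(\zeta u_n)\|_2^2=Eh_n^{-2}\|\zeta u_n\|_2^2+\|u_n\nabla\zeta\|_2^2\le\Big(Eh_n^{-2}+\frac{n^2}{50}\Big)\|\zeta u_n\|_2^2+\frac{n^2}{50}.$$
By (\ref{eq:ang}) the first term on the right can be absorbed, so $\|\zeta u_n\|_{H^1}\le Cn$. Since $\varrho\ge1/2$ on $B_1$ and outside $B_2$, we get
\begin{equation}\label{eq:decay}
\|u_n\|_{H^1(B_1)}+\|u_n\|_{H^1(B_3\setminus\overline B_2)}\le e^{-cn}.
\end{equation}
Let $\chi_2\in C_0^\infty(B_3)$ equal $1$ on $B_2$. Then $\chi_2u_n$ is in the domain of $P(h_n)$, its norm is at least $1/2$, and
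$$\|(P(h_n)-E\pm i\varepsilon)\chi_2u_n\|_2\le C(e^{-cn}+\varepsilon).$$
Both functions are supported in $B_3$. Hence $g_s^\pm(h_n,\varepsilon)\ge cn-C$ for $\varepsilon\le e^{-cn}$, and (\ref{eq:n}) completes the proof.
\eproof

The same functions prove the last assertion of Theorem \ref{T3}. They solve $\Delta u_n=W_nu_n$ in $B_3$ with the real potentials $W_n=h_n^{-2}(V-E)$, whose $L^p(B_3)$ norms are a fixed multiple of $h_n^{-2}$. By (\ref{eq:decay}) and Sobolev's inequality,
$$\|u_n\|_{L^q(B_1)}\le Ce^{-cn}\|u_n\|_{L^q(B_2)},\qquad\|u_n\|_{L^q(B_3)}\le2\|u_n\|_{L^q(B_2)}.$$
So the constant in any three-ball inequality for $u_n$ is at least $e^{c\vartheta n}/C$. By (\ref{eq:n}), this is incompatible with (\ref{eq:three}) when $\nu<0$.

\end{document}
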